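\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{fact}{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nrmk}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HL}{H_{\mathrm L}}
\newcommand{\HA}{H_{\mathrm A}}
\newcommand{\eps}{\epsilon}
\newcommand{\into}{\longrightarrow}
\numberwithin{equation}{section}

\title[Limit cycles of Li\'enard equations]{A negative answer to Smale's Problem for classical Li\'enard equations}
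\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the maximal number of limit cycles of the system $\dot x=y-F(x)$, $\dot y=-x$, with $F$ a polynomial of degree at most $n$, grows faster than every power of $n$. This settles the Li\'enard case of Smale's 13th problem. The same holds for the isolated closed solutions of polynomial Abel equations. It follows that no sharply o-minimal structure defines the first return maps of these systems with bounded format and polynomial degree. We prove that Li\'enard equations simulate arithmetic formulas, and we then apply the recent disproof of the $\tau$-conjecture for Newton polygons.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a real polynomial in one variable, and let
\[
\xi_F:=(y-F(x))\frac{\partial}{\partial x}-x\frac{\partial}{\partial y}
\]
be the corresponding \textbf{classical Li\'enard vector field} on $\RR^2$. It has exactly one singularity. Its other trajectories are its \textbf{leaves}, the compact leaves are its \textbf{cycles}, and the isolated cycles are its \textbf{limit cycles}. We write $\HL(n)$ for the supremum of the number of limit cycles of $\xi_F$ over all $F$ of degree at most $n$.

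Smale's 13th problem \cite{smale} asks whether the number $H(n)$ in Hilbert's 16th problem is bounded by a power of $n$. Smale singled out the fields $\xi_F$ as a simpler class in which to look for such a bound, and we refer to the following question as \textbf{Smale's Problem}: ``is there a $q$ such that $\HL(n)\le n^q$ for all $n$?''

Lins, de Melo and Pugh \cite{lmp} conjectured that $\HL(n)=\lfloor (n-1)/2\rfloor$. This is true for $n\le 5$ \cite{lmp,ll,oai2} and false for $n\ge6$ \cite{dpr,dd}. De Maesschalck and Huzak \cite{dh} proved $\HL(n)\ge n-2$ for $n\ge 6$, and all published lower bounds known to us are linear in $n$. Ilyashenko and Panov \cite{ip} gave upper bounds that depend on the size of the coefficients. The recent preprint \cite{oai1} proves that $H(n)$, and hence $\HL(n)$, is finite, but gives no estimate. For general polynomial fields, Liu, Qin and Sun \cite{lqs} obtained a superquadratic power lower bound, and Lundberg \cite{lundberg} a quartic one.

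A companion question, due to Pugh \cite{linsneto}, concerns the \textbf{Abel equations} $y'=p(x)y^2+q(x)y^3$. A solution on $[0,1]$ is \textbf{closed} if $y(0)=y(1)$. We write $\HA(n)$ for the supremum of the number of isolated closed solutions over all real polynomials $p,q$ of degree at most $n$.

Our interest in these numbers comes from model theory. Dolich and Speissegger \cite{ds} showed that a polynomial field has finitely many limit cycles exactly when its progression map induces an o-minimal structure on each transversal, and they asked for a counterpart for Hilbert's 16th problem. O-minimality of the return maps in families would explain why uniform bounds exist \cite{krs,spe}. Its quantitative form, the sharp o-minimality of Binyamini, Novikov and Zak \cite{bnz}, would make the bounds polynomial. Two questions therefore arise:
\begin{enumerate}
\item[(i)] how complicated can the return map of a field of degree $n$ be?
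\item[(ii)] is it tame in the sharp sense, at least for the fields $\xi_F$?
\end{enumerate}

We answer (i) in terms of arithmetic formulas. A \textbf{formula} is a finite binary tree whose inputs are monomials $cz^a$, with $c\in\RR$ and $a\in\ZZ$, and whose other nodes are labelled by $+$ or $\times$. It computes a Laurent polynomial in $z$. Its \textbf{depth} is that of the tree, and its \textbf{height} is the largest $|a|$ occurring in an input.

\begin{thmA}
There is an absolute constant $C$ with the following property. Let $\varphi$ be computed by a formula of depth at most $d$ and height at most $E$, and assume that $\varphi$ has $N$ sign changes on $(0,\infty)$. Then
\[
\HL(n)\ge N-2\quad\text{and}\quad\HA(n)\ge N-2
\]
for all $n\ge 32^d\,\big(\log_2(E+d+8)\big)^C$.
\end{thmA}

Thus, up to a polynomial loss, a Li\'enard equation oscillates as much as any formula, and a monomial of exponentially large degree costs only a polynomial amount. The proof has to overcome three difficulties.

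First, $\xi_F$ has no saddles, which are the usual source of power functions in return maps. We use instead leaves that pass just above a maximum of $F$ of order $2k$. Such a passage displaces a leaf at height $u$ by an amount approximately proportional to $u^{-1+1/(2k)}$. As $k$ runs through the first few primes, these exponents generate an exponentially fine lattice.

Second, all passages on one side of the $y$-axis displace leaves in the same direction, whereas we multiply by means of commutators, and these require inverses. We show that one finite difference of high order removes this restriction at polynomial cost.

Third, the leaves must return along a slow manifold, where they are exponentially sensitive to the coefficients of $F$. We make the two half-planes cancel each other's effect by the Borsuk--Ulam Theorem.

To apply Theorem A we need formulas with many sign changes. The \textbf{Newton polygon} of $f\in\CC[X,Y]$ is the convex hull of the exponents of its monomials. The $\tau$-conjecture for Newton polygons of Koiran, Portier, Tavenas and Thomass\'e \cite{kptt} says that the Newton polygon of a sum of $k$ products of $r$ polynomials, each with at most $t$ monomials, has a number of edges bounded by a polynomial in $krt$. It is disproved in the preprint \cite[Theorem 1.1]{tau}. We use this in the following form.

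\begin{fact}
For every $A>0$, there are positive integers $k,r,t$ and polynomials $f_{ij}\in\CC[X,Y]$, each with at most $t$ monomials, such that the Newton polygon of $\sum_{i=1}^k\prod_{j=1}^r f_{ij}$ has more than $(2krt)^A$ edges.
\end{fact}

The Fact says nothing about the size of the exponents, while Theorem A needs them to be at most exponential. We obtain this control by iterating a single example (Proposition \ref{iterate}). Our main result follows:

\begin{thmB}
We have
\[
\lim_{n\to\infty}\frac{\log \HL(n)}{\log n}=\lim_{n\to\infty}\frac{\log \HA(n)}{\log n}=\infty .
\]
In particular, Smale's Problem has a negative answer.
\end{thmB}

The same is true if $F$ is required to be monic of odd degree, as in \cite{smale}; see Remark \ref{odd}. The Fact is the only non-classical result used, and it enters only in the last step. Independently of it, our arguments show that a polynomial bound on $\HL$ or on $\HA$ implies the conjecture of \cite{kptt}.

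Finally, Theorem B answers (ii). For $F$ with $F(0)=0$, let $r_F$ be the partially defined first return map of $\xi_F$ to the positive $y$-axis.

\begin{thmC}
There is no sharply o-minimal expansion of the real field in which the maps $r_F$ are definable with bounded format and with degree bounded by a polynomial in $\deg F$.
\end{thmC}

Several ingredients have a history. The evaluation of formulas by commutators goes back to Barrington and to Ben-Or and Cleve \cite{bc}, and the extraction of one coefficient by interpolation is a standard device of algebraic complexity, usually credited to Ben-Or. Commutators of return maps appear in Gavrilov's work \cite{gav} on higher Melnikov functions, and words are used to produce limit cycles in \cite{lqs}. Our cycles are canard cycles, as are those of \cite{dpr,dd,dh}, and the exponent in Lemma \ref{lower} is a slow divergence integral. We prove the few estimates we need directly.

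The paper proceeds as follows. In Section \ref{passage}, we introduce passage maps and oscillating chains of such maps. In Sections \ref{realize} and \ref{closing}, we turn an oscillating chain into an Abel equation and a Li\'enard equation. In Section \ref{words}, we represent formulas by words in the passage maps and their inverses. We eliminate the inverses in Section \ref{signs}, which completes the proof of Theorem A. Section \ref{newton} deals with the size of the exponents, and Theorems B and C are proved in Section \ref{consequences}. Section \ref{final} lists some questions.

\smallskip
\noindent\textbf{Global conventions.} A real function on an interval \textbf{has $N$ sign changes} if it takes nonzero values of alternating signs at some $N+1$ increasing points. For continuous functions on a compact interval, this is an open condition in the uniform topology. We write $S^2$ for the unit sphere in $\RR^3$, with points $e=(e_0,e_1,e_2)$.

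\section{Passage maps}\label{passage}

For an integer $k\ge1$ and $c\in\RR$, we consider the equation
\begin{equation}\label{inner}
\frac{dU}{ds}=\frac{c}{U+s^{2k}},\qquad U>0 .
\end{equation}

\begin{df}
If a solution of \eqref{inner} on $\RR$ tends to $u>0$ at $-\infty$ and has a positive limit at $+\infty$, we denote the latter by $T_k(c)(u)$. We call $T_k(c)$ the \textbf{passage map} of \textbf{type} $k$ and \textbf{strength} $c$.
\end{df}

\begin{lemma}\label{basic}
\begin{enumerate}
\item The map $(c,u)\mapsto T_k(c)(u)$ is defined and analytic on an open set containing $[0,\infty)\times(0,\infty)$.
\item $T_k(-c)$ is the inverse of $T_k(c)$.
\item $T_k(c)(u)=u+c\,\kappa_k\,u^{-1+1/(2k)}+O(c^2)$, with a constant $\kappa_k>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $s=\tan\theta$, equation \eqref{inner} becomes
\[
\frac{dU}{d\theta}=\frac{c\cos^{2k-2}\theta}{U\cos^{2k}\theta+\sin^{2k}\theta},
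\]
which is analytic for $U>0$ and $|\theta|\le\pi/2$. If $c\ge0$, then $U$ is nondecreasing and the right-hand side stays bounded, so solutions exist on the whole interval. This gives (1). The substitution $\theta\mapsto-\theta$ gives (2). The coefficient of $c$ in (3) is $\int_\RR ds/(u+s^{2k})$, so $\kappa_k=\int_\RR ds/(1+s^{2k})$.
\end{proof}

Given types $k_1,\dots,k_m$ and $c\in(0,\infty)^m$, we put
\[
P_c:=T_{k_1}(c_1)\circ\cdots\circ T_{k_m}(c_m).
\]

\begin{df}\label{chain}
An \textbf{$N$-oscillating chain} of \textbf{length} $m$ and \textbf{type at most} $K$ consists of types $k_1,\dots,k_m\le K$, a continuous map $c:S^2\into(0,\infty)^m$ and a compact interval $I\subseteq(0,\infty)$ such that, for every $e\in S^2$, the function $P_{c(e)}-P_{c(-e)}$ has $N$ sign changes on $I$.
\end{df}

Note that all strengths in a chain are positive. The maps $P_{c(e)}$ and $P_{c(-e)}$ will be realized in the right and the left half-plane, respectively.

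\section{Realizing a chain}\label{realize}

In this section and the next, we fix an $N$-oscillating chain as in Definition \ref{chain}. We put $\rho:=m+1$ and
\[
F_0(x):=x^2(x^2-\rho^2)\prod_{i=1}^m(x^2-i^2)^{2K+2}.
\]
For $i=1,\dots,m$, let $\alpha_i>0$ be such that $F_0(x)\sim-\alpha_i(x-i)^{2K+2}$ as $x\to i$, and put
\[
\beta_i(e):=\frac1{\alpha_i}\left(\frac{i}{c_i(e)}\right)^{2k_i},\qquad n_i:=2K+2-2k_i .
\]
Each $n_i$ is even and at least $2$. For $w>0$ and $e\in S^2$, we define
\[
F_{w,e}(x):=F_0(x)\left(1+\frac1w\sum_{i=1}^m\left[\beta_i(e)\Big(\frac w{x-i}\Big)^{n_i}+\beta_i(-e)\Big(\frac w{x+i}\Big)^{n_i}\right]\right).
\]
The following are immediate:
\begin{itemize}
\item[(F1)] $F_{w,e}$ is a polynomial of degree $4m(K+1)+4$, and it is divisible by $x^2(x^2-\rho^2)$;
\item[(F2)] $F_{w,e}(-x)=F_{w,-e}(x)$;
\item[(F3)] $F_{w,e}\le F_0\le0$ on $[-\rho,\rho]$;
\item[(F4)] $F_{w,e}\to F_0$ coefficientwise as $w\to0$, uniformly in $e$.
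\end{itemize}
We also put
\[
\sigma:=w^{2K+1}\quad\text{and}\quad\eps:=\sigma^2/w ,
\]
so that $\eps/\sigma=\sigma/w=w^{2K}\to0$. We study the system
\begin{equation}\label{system}
\dot x=y-F(x),\qquad\dot y=-\eps x,\qquad\text{where }F=F_{w,e}.
\end{equation}
Dividing $y$ by $\sqrt\eps$ and rescaling time turns \eqref{system} into $\xi_{F/\sqrt\eps}$. Off the graph of $F$, its leaves are the solutions of
\begin{equation}\label{leaf}
\frac{dy}{dx}=-\frac{\eps x}{y-F(x)} .
\end{equation}
All limits below are taken as $w\to0$, and all implied constants are independent of $w$ and $e$.

Let $p>0$. By (F3), the solution of \eqref{leaf} with $y(\rho)=\sigma p$ exists on $[0,\rho]$ and increases as $x$ decreases. We put $U_{w,e}(p):=y(0)/\sigma$; this is an analytic function of $p$.

\begin{lemma}\label{upper}
Assume that, along a sequence, $w\to0$, $e_w\to e$ and $p_w\to p>0$. Then $U_{w,e_w}(p_w)\to P_{c(e)}(p)$.
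\end{lemma}

\begin{proof}
The function $u:=y/\sigma$ is at least $p/2$ for small $w$, and it satisfies
\[
-\frac{du}{dx}=\frac1w\cdot\frac{x}{u+|F(x)|/\sigma}.
\]
On $[0,\frac12]\cup[\rho-\frac12,\rho]$, we have $|F|\ge|F_0|\ge\gamma x^2(\rho-x)$ for some $\gamma>0$. So the variation of $u$ on these two intervals is $O\big(\frac\sigma w\log\frac1\sigma\big)=o(1)$.

The rest of $[0,\rho]$ is covered by the intervals $|x-i|\le\frac12$, for $i=1,\dots,m$. On the $i$-th of them we put $x=i-ws$, so that
\begin{equation}\label{rescaled}
\frac{du}{ds}=\frac{i-ws}{u+|F(i-ws)|/\sigma},\qquad |s|\le\frac1{2w}.
\end{equation}
In the definition of $F$, the term containing $(w/(x-i))^{n_i}$ contributes
\[
(1+o(1))\,\alpha_i\beta_i(e)\,s^{2k_i}=(1+o(1))\,\big(is/c_i(e)\big)^{2k_i}
\]
to $|F|/\sigma$, and the other terms contribute $O(w)$, uniformly for bounded $s$. All terms have the same sign, so we also have $|F|/\sigma\ge\gamma's^{2k_i}$ on the whole interval, for some $\gamma'>0$. Hence the variation of $u$ on $\{|s|\ge S\}$ is $O(1/S)$. On $[-S,S]$, equation \eqref{rescaled} converges to
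\[
\frac{du}{ds}=\frac{i}{u+(is/c_i(e))^{2k_i}},
\]
which is \eqref{inner} with type $k_i$ and strength $c_i(e)$, in the variable $is/c_i(e)$. Letting first $w\to0$ and then $S\to\infty$, we see that the transition from $x=i+\frac12$ to $x=i-\frac12$ converges to $T_{k_i}(c_i(e))$, locally uniformly in $u$. The lemma follows by composing these transitions for $i=m,\dots,1$.
\end{proof}

This already suffices for Abel equations.

\begin{cor}\label{abel}
$\HA\big(4m(K+1)+4\big)\ge N$.
\end{cor}

\begin{proof}
Fix any $e$. By Lemma \ref{upper}, for small $w$ the analytic function $U_{w,e}-U_{w,-e}$ has $N$ sign changes, and hence at least $N$ isolated zeros. By (F2), $p$ is a zero if and only if \eqref{leaf} has a solution on $[-\rho,\rho]$ with $y(-\rho)=y(\rho)=\sigma p$. The substitution $Y=1/(y-F(x))$ turns \eqref{leaf} into
\[
Y'=F'(x)\,Y^2+\eps x\,Y^3 .
\]
Since $F(\pm\rho)=0$, the isolated zeros give isolated solutions with $Y(-\rho)=Y(\rho)$. Now map $[-\rho,\rho]$ affinely onto $[0,1]$.
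\end{proof}

\section{Closing the leaves}\label{closing}

We keep the notation of Section \ref{realize}. Choose $0<p_0<p_1$ with $I\subseteq(p_0,p_1)$, and put
\[
p_2:=p_1+1,\qquad\mu:=F_0'(\rho)>0,\qquad a(p):=\rho+\sigma p/\mu .
\]
By (F1) and (F4), there is an $M>0$ such that, for small $w$,
\begin{equation}\label{slopes}
|F'(x)|\le Mx\ \text{ on }[0,a(p_2)],\qquad F'(x)=\mu+o(1)\ \text{ on }[\rho,a(p_2)].
\end{equation}

Let $p\in[p_0,p_2]$, and consider the leaf of \eqref{system} through the point $(a(p),F(a(p)))$. In backward time it moves to the left above the graph of $F$, and in forward time it moves to the left below this graph. We call these two pieces its \textbf{upper arc} and its \textbf{lower arc}. The distance $v:=|y-F(x)|$ satisfies
\begin{equation}\label{arcs}
-\frac{dv}{dx}=\frac{\eps x}{v}\pm F'(x),
\end{equation}
with the sign $+$ on the upper arc and $-$ on the lower arc. By \eqref{slopes}, the right-hand side is positive if $x>0$ and $v<\eps/M$, and it is bounded if $v\ge\eps/M$. So both arcs reach the $y$-axis without meeting the graph again. We denote the heights at which they do so by
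\[
A_{w,e}(p)>0\quad\text{and}\quad B_{w,e}(p)<0 .
\]
The graph of $F$ and the $y$-axis are transverse to the field away from the origin. Hence these functions are analytic in $p$ with nonzero derivative, and continuous in $e$. Since distinct leaves do not cross, $B_{w,e}$ is decreasing.

\begin{lemma}\label{top}
Assume that, along a sequence, $w\to0$, $e_w\to e$ and $p_w\to p\in(p_0,p_2)$. Then $A_{w,e_w}(p_w)/\sigma\to P_{c(e)}(p)$.
\end{lemma}

\begin{proof}
Write $a=a(p_w)$. On $[\rho,a]$ the upper arc satisfies $-dv/dx\ge\eps/v$, so $v^2\ge2\eps(a-x)$. By \eqref{leaf},
\[
y(\rho)-F(a)=\int_\rho^a\frac{\eps x}{v}\,dx=O(\sqrt{\eps\sigma})=o(\sigma).
\]
Since $F(a)=\sigma(p+o(1))$, the lemma follows from Lemma \ref{upper}.
\end{proof}

The lower arcs are exponentially close to each other. We need to know only their relative positions.

\begin{lemma}\label{lower}
Uniformly for $e\in S^2$ and $p\in[p_0,p_1]$, we have
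\[
\Lambda_{w,e}(p):=\frac\eps\sigma\,\log\frac{B_{w,e}(p_0)-B_{w,e}(p_2)}{B_{w,e}(p)-B_{w,e}(p_2)}\ \longrightarrow\ \frac\mu\rho\,(p-p_0).
\]
\end{lemma}

\begin{proof}
Let $v$ and $v_2$ be the distance functions of the lower arcs belonging to $p$ and $p_2$. We first estimate $v_2$. With $v_2=\eps V$ and $x=a(p_2)-\eps t$, equation \eqref{arcs} reads
\[
\frac{dV}{dt}=\frac{\rho+o(1)}{V}-\mu+o(1)
\]
as long as $x\ge\rho$. So, given $\eta>0$ and $w$ small enough, $V$ enters the $\eta$-neighborhood of $\rho/\mu$ in bounded time and stays there. The point $x=a(p_1)$ corresponds to $t=\sigma/(\mu\eps)\to\infty$. Therefore
\begin{equation}\label{slow}
v_2=(1+o(1))\,\eps\rho/\mu\quad\text{uniformly on }[\rho,a(p_1)].
\end{equation}
As $x$ decreases, $v_2$ increases whenever $v_2<\eps/M$. Hence there is a $\gamma>0$ such that $v_2\ge\gamma\eps$ on $[0,a(p_1)]$.

Now put $\Delta:=v_2-v>0$ on $[0,a(p)]$. Then $\Delta(a(p))=v_2(a(p))$ and $\Delta(0)=B_{w,e}(p)-B_{w,e}(p_2)$. By \eqref{arcs} we have $\Delta'=\eps x\Delta/(vv_2)\ge0$, and therefore
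\[
\frac{\Delta'}{\Delta}=\frac{\eps x}{vv_2}=\frac{\eps x}{v_2^2}+\frac{\Delta'}{v_2}.
\]
The integral of the last term over $[0,a(p)]$ lies between $0$ and $v_2(a(p))/(\gamma\eps)$, so it is bounded. Thus
\[
\log\big(B_{w,e}(p)-B_{w,e}(p_2)\big)=\log\eps-\int_0^{a(p)}\frac{\eps x}{v_2^2}\,dx+O(1).
\]
Subtracting this from the same formula for $p_0$ and using \eqref{slow}, we get
\[
\Lambda_{w,e}(p)=\frac\eps\sigma\int_{a(p_0)}^{a(p)}\frac{\eps x}{v_2^2}\,dx+O\Big(\frac\eps\sigma\Big)=\frac\mu\rho\,(p-p_0)+o(1).\qedhere
\]
\end{proof}

\begin{prop}\label{lienard}
$\HL\big(4m(K+1)+4\big)\ge N$.
\end{prop}

\begin{proof}
For each small $w$, we apply the Borsuk--Ulam Theorem to the continuous map $e\mapsto(B_{w,e}(p_0),B_{w,e}(p_2))$ from $S^2$ to $\RR^2$. We obtain a point $e_w$ such that this map has the same value at $e_w$ and $-e_w$. Passing to a sequence $w\to0$, we may assume that $e_w$ converges to some $e$.

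The maps $B_{w,e_w}$ and $B_{w,-e_w}$ are analytic diffeomorphisms from $[p_0,p_2]$ onto the same interval, so
\[
\pi_w:=B_{w,-e_w}^{-1}\circ B_{w,e_w}
\]
is an analytic diffeomorphism of $[p_0,p_2]$. By the choice of $e_w$, we have $\Lambda_{w,-e_w}\circ\pi_w=\Lambda_{w,e_w}$. The functions $\Lambda_{w,\pm e_w}$ are increasing on $[p_0,p_2)$, and by Lemma \ref{lower} they converge on $[p_0,p_1]$ to the same strictly increasing function. Hence $\pi_w(p)\to p$ for every $p\in(p_0,p_1)$.

By (F2), the reflection $x\mapsto-x$ maps the leaves of the system for $F_{w,e_w}$ to those of the system for $F_{w,-e_w}$. So in the system for $F_{w,e_w}$, the leaf belonging to $p$ starts at $(0,A_{w,e_w}(p))$, passes through $(0,B_{w,e_w}(p))$, and first returns to the positive $y$-axis at the height $A_{w,-e_w}(\pi_w(p))$. It is a cycle if and only if $p$ is a zero of the analytic function
\[
\delta_w:=A_{w,e_w}-A_{w,-e_w}\circ\pi_w .
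\]
By Lemma \ref{top}, $\delta_w/\sigma\to P_{c(e)}-P_{c(-e)}$ pointwise on $(p_0,p_1)$. For small $w$ in our sequence, $\delta_w$ therefore has $N$ sign changes, and hence at least $N$ isolated zeros. These give distinct limit cycles.
\end{proof}

\begin{nrmk}\label{odd}
The sign changes of $\delta_w$ survive small perturbations of $F$. The degree $n$ of $F$ is even, so adding $\eta x^{n+1}$ with small $\eta>0$ gives an example of odd degree. A homothety of the plane replaces $F(x)$ by $F(\lambda x)/\lambda$, so we can then make $F$ monic.
\end{nrmk}

\section{Words and formulas}\label{words}

It remains to construct oscillating chains. In this section we work with formal series and allow strengths of both signs.

Let $\D$ be the ring of linear differential operators in $\partial=d/du$ with real analytic coefficients on $(0,\infty)$. For $a\in\RR$ we put $L_a:=u^{a+1}\partial$, so that
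\[
[L_a,L_{a'}]=(a'-a)L_{a+a'} .
\]
By Taylor's formula, the substitution $f\mapsto f\circ T_k(c)$ defines a series $\tau_k(c)\in\D[[c]]$. By Lemma \ref{basic}, $\tau_k(-c)=\tau_k(c)^{-1}$ and
\begin{equation}\label{letter}
\tau_k(c)=1+c\,\kappa_kL_{a_k}+O(c^2),\qquad\text{where }a_k:=-2+\frac1{2k}.
\end{equation}

We fix an integer $b\ge3$, let $q_1<\dots<q_b$ be the first $b$ primes, and put
\[
K:=q_b,\qquad Q:=2q_1\cdots q_b,\qquad z:=u^{1/Q}.
\]
By Chebyshev's estimate, $K=O(b^2)$. The implied constants in the numerical bounds of this section are absolute.

\begin{df}
A \textbf{word} of length $\ell$ is a product
\[
W(s)=\tau_{k_1}(\lambda_1s)\cdots\tau_{k_\ell}(\lambda_\ell s),\qquad\text{with } k_i\le K\text{ and }\lambda_i\in\RR .
\]
We let $\V(D,\ell)$ be the set of all vector fields $V=\psi(u)\partial$ for which there is a word $W$ of length at most $\ell$ with $W(s)=1+s^DV+O(s^{D+1})$.
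\end{df}

The inverse of a word is a word of the same length, and $L_{a_k}\in\V(1,1)$ for $k\le K$ by \eqref{letter}.

\begin{lemma}\label{closure}
Let $V\in\V(D,\ell)$ and $\tilde V\in\V(\tilde D,\tilde\ell)$. Then
\begin{enumerate}
\item $\lambda V\in\V(D,\ell)$ for all $\lambda\in\RR$;
\item $V+\tilde V\in\V(D,\ell+\tilde\ell)$ if $D=\tilde D$;
\item $[V,\tilde V]\in\V(D+\tilde D,2\ell+2\tilde\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ and $\tilde W$ be corresponding words. For (1) use $W(|\lambda|^{1/D}s)^{\pm1}$, and for (2) use $W\tilde W$. For (3), note that
\[
W\tilde WW^{-1}\tilde W^{-1}=1+(W\tilde W-\tilde WW)W^{-1}\tilde W^{-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{monomials}
There are $\theta_0\in\RR$, $D_0=O(K^3)$ and $\ell_0=O(K^{10})$ such that $z^aL_{\theta_0}\in\V(D_0,\ell_0)$ for all integers $a$ with $|a|\le2^b$.
\end{lemma}

\begin{proof}
By the Chinese Remainder Theorem, there are integers $r_i$ such that
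\[
\frac{a}{q_1\cdots q_b}=r_0+\sum_{i=1}^b\frac{r_i}{q_i}\quad\text{and}\quad 0\le r_i<q_i\ \text{ for }i\ge1 .
\]
The left-hand side has absolute value at most $1$, so $|r_0|\le b+1$. Writing $r_0=2r_0/2$, we obtain
\[
\frac aQ=\sum_{k=2}^K\frac{n_k}{2k},\qquad\text{with }n_k\in\ZZ\text{ and }\sum|n_k|=O(K^2).
\]
Replacing $(n_2,n_4)$ by $(n_2-j,n_4+2j)$ preserves this equation and adds $j$ to $\sum n_k$. So we may also assume that $\sum n_k=0$, and then $\sum n_ka_k=a/Q$.

Fix, independently of $a$, a list of $2^h=O(K^3)$ types from $\{2,\dots,K\}$ in which every type occurs more often than our bound on $\sum|n_k|$. Let $\theta$ be the sum of the $a_k$ over this list. Changing the multiplicity of each $k$ by $n_k$, we get a list of $2^h$ types for which this sum is $\theta+a/Q$.

For $\alpha\le\beta<-3/2$, we have
\[
\big[[L_\alpha,L_{-3/2}],L_\beta\big]=-\big(\alpha+\tfrac32\big)\big(\beta-\alpha+\tfrac32\big)L_{\alpha+\beta-3/2},
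\]
and the coefficient is nonzero. Since $a_1=-3/2$, Lemma \ref{closure} shows that $L_\alpha,L_\beta\in\V(D,\ell)$ implies $L_{\alpha+\beta-3/2}\in\V(2D+1,10\ell)$. As $a_k<-3/2$ for $k\ge2$, we can combine the fields $L_{a_k}$ of our list in pairs, $h$ times in succession. The result is
\[
L_{\theta_0+a/Q}\in\V(2^{h+1}-1,10^h),\qquad\text{where }\theta_0:=\theta-\tfrac32(2^h-1).
\]
Since $L_{\theta_0+a/Q}=z^aL_{\theta_0}$, the lemma is proved.
\end{proof}

\begin{prop}\label{formulas}
Let $\varphi$ be computed by a formula of depth at most $d$ and height at most $E$, and assume that $E+d+2\le2^b$. Then there is a $\theta\in\RR$ such that
\[
z^\nu\varphi(z)L_\theta\in\V(2^dD_0,16^d\ell_0)\qquad\text{for }\nu=0,1,2 .
\]
\end{prop}

\begin{proof}
Let $\F_0(M)$ be the set of all monomials $cz^a$ with $|a|\le M$, and put
\[
\F_{i+1}(M):=\{f_1f_2+f_3f_4:\ f_1,\dots,f_4\in\F_i(M)\}.
\]
All these sets contain $0$ and $1$, so $\varphi\in\F_d(E)$. By induction on $i$, we have $z\F_i(M)\subseteq\F_i(M+1)$. Hence $z^\nu\varphi\in\F_d(2^b-d)$ for $\nu\le 2$. Put $\theta_{i+1}:=2\theta_i+1/Q$. It now suffices to show, for $i\le d$, that
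\[
fL_{\theta_i}\in\V(2^iD_0,16^i\ell_0)\qquad\text{for all }f\in\F_i(2^b-i).
\]
For $i=0$, this follows from Lemmas \ref{monomials} and \ref{closure}(1). Assume it for some $i<d$, let $f,g\in\F_i(2^b-i-1)$ and write $L=L_{\theta_i}$. The inductive hypothesis applies to $f$, $g$, $zf$ and $zg$, and we have
\[
[fL,zgL]-[zfL,gL]=2fg\,L(z)\,L=\frac2Q\,fg\,L_{\theta_{i+1}} .
\]
So $fgL_{\theta_{i+1}}\in\V(2^{i+1}D_0,8\cdot16^i\ell_0)$ by Lemma \ref{closure}. Adding two such products completes the induction.
\end{proof}

\section{Removing the signs}\label{signs}

We now pass from words to chains. We make all strengths positive by adding the same number to each of them, which creates error terms much larger than the field we want. However, we repeat the word in blocks indexed by $j$, with $s$ proportional to $j^2$. The errors then have lower degree in $j$ than the wanted term, and a finite difference in $j$ removes them all at once.

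\begin{prop}\label{positive}
Let $\psi_\nu\partial\in\V(D,\ell)$ for $\nu=0,1,2$, and let $I\subseteq(0,\infty)$ be a compact interval. Assume that $\psi_e:=\sum e_\nu\psi_\nu$ has $N$ sign changes on $I$ for every $e\in S^2$. Then there is an $N$-oscillating chain of length at most $12D\ell$ and type at most $K$.
\end{prop}

\begin{proof}
Let $W_0,W_1,W_2$ be corresponding words, and let $e\in S^2$. The product
\[
\prod_{\nu=0}^2W_\nu(s+\delta e_\nu)\,W_\nu(s)^{-1}
\]
consists of at most $6\ell$ factors $\tau_k(\cdot)$. Let $\Omega(t,s,\delta)\in\D[[t,s,\delta]]$ be obtained from it by adding $t$ to the argument of every factor. Then
\begin{equation}\label{omega}
\Omega(0,s,0)=1,\qquad\frac{\partial\Omega}{\partial\delta}(0,s,0)=Ds^{D-1}\psi_e\partial+O(s^D).
\end{equation}

Put $J:=2D-2$ and $r_j:=(-1)^{J-j}\binom Jj$. Recall that $\sum_{j=0}^Jr_jj^i$ equals $0$ for $i<J$ and $J!$ for $i=J$. Fix $\eta>0$ such that $|\lambda|\eta J^2<1$ for all coefficients $\lambda$ occurring in the three words, and define
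\[
\Pi(\eps,\delta):=\prod_{j=0}^J\Omega(\eps,\eta\eps j^2,r_j\delta),
\]
with $j$ increasing from left to right. We claim that
\begin{equation}\label{claim}
\frac{\partial\Pi}{\partial\delta}(\eps,0)=J!\,D\,(\eta\eps)^{D-1}\,\psi_e\partial+O(\eps^D).
\end{equation}

To see this, let $\R$ be the ring of all series $\sum_nR_n(j)\eps^n$ in which $R_n\in\D[j]$ has degree at most $2n$ in $j$. Let $\I$ be the two-sided ideal of those series with $R_0=0$ and $\deg R_n<2n$ for $n\ge1$. Put
\[
\omega(j):=\Omega(\eps,\eta\eps j^2,0)=\sum_n\omega_n(j)\eps^n .
\]
By \eqref{omega}, $\Omega(t,s,0)-1$ is divisible by $t$. So $\omega_0=1$ and $\deg\omega_n\le2n-2$ for $n\ge1$. Next, put $G(0):=1$ and
\[
G(j):=\omega(0)\cdots\omega(j-1)=\sum_nG_n(j)\eps^n .
\]
Then $G_0=1$, and for $n\ge1$ we have
\[
G_n(j+1)-G_n(j)=\sum_{i=1}^nG_{n-i}(j)\,\omega_i(j).
\]
By induction on $n$, the right-hand side is a polynomial in $j$ of degree at most $2n-2$, and $G_n$ is a polynomial of degree at most $2n-1$. Thus $\omega$ and $G$ belong to $1+\I$, and so do their inverses.

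By the product rule,
\[
\frac{\partial\Pi}{\partial\delta}(\eps,0)=\Big(\sum_{j=0}^Jr_jZ(j)\Big)\,\Pi(\eps,0),
\]
where
\[
Z(j):=G(j)\,\frac{\partial\Omega}{\partial\delta}(\eps,\eta\eps j^2,0)\,\omega(j)^{-1}G(j)^{-1}.
\]
The series $Z$ lies in $\R$ and is congruent to $\frac{\partial\Omega}{\partial\delta}(0,\eta\eps j^2,0)$ modulo $\I$. For $n<D-1$, its coefficient of $\eps^n$ has degree less than $J$. By \eqref{omega}, its coefficient of $\eps^{D-1}$ is $D\eta^{D-1}j^J\psi_e\partial$ plus terms of degree less than $J$. Since $\Pi(\eps,0)=1+O(\eps)$, this proves \eqref{claim}.

Now number the factors of $\Pi$ from right to left, so that
\[
\Pi=\tau_{k_m}(c_m)\cdots\tau_{k_1}(c_1),\qquad m\le6\ell(J+1)\le12D\ell .
\]
Each strength has the form $c_i(e)=\eps\gamma_i+\delta\,l_i(e)$, where $l_i$ is a linear form, and $\gamma_i>0$ by the choice of $\eta$. By Lemma \ref{basic}(1), the composition $P_{c(e)}(u)$ is defined and analytic for $(\eps,\delta)$ near $0$, $e\in S^2$ and $u\in I$. Its Taylor series in $(\eps,\delta)$ is the result of applying $\Pi$ to the function $u$. So by \eqref{claim},
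\[
\lim_{\eps\to0}\ \lim_{\delta\to0}\ \frac{P_{c(e)}-P_{c(-e)}}{2\delta\,J!\,D\,(\eta\eps)^{D-1}}=\psi_e ,
\]
and both limits are uniform on $S^2\times I$.

The functions $\psi_e$ form a compact subset of the open set of all continuous functions on $I$ with $N$ sign changes. Hence, if we choose first $\eps>0$ and then $\delta>0$ small enough, every $P_{c(e)}-P_{c(-e)}$ has $N$ sign changes on $I$, and all $c_i(e)$ are positive.
\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $N>2$. Put $b:=\lceil\log_2(E+d+8)\rceil$, and let $\psi_\nu\partial$ be the three fields of Proposition \ref{formulas}. Then
\[
\psi_e=u^{\theta+1}\,(e_0+e_1z+e_2z^2)\,\varphi(z).
\]
Let $I\subseteq(0,\infty)$ be a compact interval whose interior contains all $u>0$ with $\varphi(u^{1/Q})=0$. At least $N$ positive zeros of $\varphi$ have odd order, and the quadratic factor vanishes at no more than two of them. So $\psi_e$ has $N-2$ sign changes on $I$.

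Proposition \ref{positive} gives an $(N-2)$-oscillating chain of type at most $K$ and length $m\le12\cdot32^dD_0\ell_0$. We have
\[
4m(K+1)+4=O(32^dK^{14})=O(32^db^{28}),
\]
so the theorem follows from Corollary \ref{abel} and Proposition \ref{lienard}.
\end{proof}

\section{Iterating Newton polygons}\label{newton}

In this section we also use \textbf{rational formulas}. Their inputs are Laurent monomials with complex coefficients, in $z$ or in $(X,Y)$, and their other nodes are labelled by $+$, $\times$ or $\div$. Such a formula is \textbf{defined} at a point if no division by zero occurs there. In two variables, the height refers to the exponents of $X$ only.

\begin{lemma}\label{real}
Let $\Psi$ be a rational formula in $z$ of depth $d$ and height $E$. Then there is a formula of depth at most $4d+2$ and height at most $E$ that has the same sign as $\operatorname{Re}\Psi(z)$ at every $z>0$ where $\Psi$ is defined.
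\end{lemma}

\begin{proof}
We compute a numerator and a denominator at each node by the usual rules for fractions. This gives $\Psi=P/Q$, where $P$ and $Q$ are computed without division in depth at most $2d$, and $Q\ne0$ wherever $\Psi$ is defined. Computing real and imaginary parts at each node doubles the depth once more, since changes of sign can be moved to the inputs. Now take $\operatorname{Re}P\operatorname{Re}Q+\operatorname{Im}P\operatorname{Im}Q$.
\end{proof}

For a nonzero $f\in\CC[X^{\pm1},Y^{\pm1}]$, we put
\[
h_f(t):=\min\{at+b:\ X^aY^b\text{ occurs in }f\}.
\]
This function is concave and piecewise linear with integer slopes. Its breakpoints correspond to the non-vertical edges on the lower side of the Newton polygon of $f$.

\begin{prop}\label{iterate}
Let $f$ be computed by a rational formula of depth $d$ without divisions, and assume that $h_f$ has $N\ge1$ breakpoints. Then there is an $E$ such that, for every $j\ge1$, some formula of depth at most $4j(d+4)+6$ and height at most $E^j$ has $N^j$ sign changes on $(0,\infty)$.
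\end{prop}

\begin{proof}
We build from $h:=h_f$ a piecewise linear map with $N$ full branches, and then realize its iterates as orders of magnitude of rational formulas.

Replacing $Y$ by a power of $Y$, we may assume that the breakpoints $t_1,\dots,t_N$ are more than $2$ apart. Put
\[
g(t):=2h(t)-h(t-1)-h(t+1).
\]
On $[t_\nu-1,t_\nu]$ we have $g(t)=s_\nu(t+1-t_\nu)$, where $s_\nu\ge1$ is the drop in the slope of $h$ at $t_\nu$. So there is a compact interval $J_\nu\subseteq(t_\nu-1,t_\nu)$ that $g$ maps increasingly onto $[\frac14,\frac12]$. Put $J:=\bigcup J_\nu$, choose a positive integer $R$ with $J\subseteq[-R,R]$, and put $G:=8Rg-3R$. Then $G$ maps each $J_\nu$ increasingly onto $[-R,R]$. Writing $G^j$ for the $j$-th iterate, we see that
\[
S_j:=\{t\in[-R,R]:\ G^i(t)\in J\text{ for }0\le i<j\}
\]
is a union of $N^j$ disjoint compact intervals, each of which $G^j$ maps increasingly onto $[-R,R]$.

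The compact set $J':=J+\{-1,0,1\}$ contains no breakpoint. So there is a $\gamma\in(0,1]$ such that, for every $x\in J'$,
\begin{equation}\label{leading}
f(\eps^x,\eps)=c(x)\,\eps^{h(x)}\big(1+O(\eps^\gamma)\big)\quad\text{as }\eps\to0^+,
\end{equation}
with $c(x)\ne0$. Choose $M_0$ such that $2^d|ax+b|\le M_0$ for all inputs $cX^aY^b$ of the formula for $f$ and all $|x|\le R+1$. Then choose an integer $M_1\ge2M_0+1$ that bounds all these $|a|$, and put
\[
M_2:=16R+\lceil1/\gamma\rceil,\qquad E:=2M_1M_2 .
\]

\smallskip\noindent\textbf{Claim.} For all integers $j\ge0$, $M\ge1$ and $\lambda$ with $|\lambda|\le M$, there is a rational formula $\Psi_{j,\lambda,M}(X,Y)$ of depth at most $j(d+4)$ and height at most $E^jM$ with the following property. For every $t\in S_j$, it is defined at $(\eps^t,\eps)$ for all small $\eps>0$, and
\[
\Psi_{j,\lambda,M}(\eps^t,\eps)=\eps^{\lambda G^j(t)}\big(1+O(\eps^M)\big).
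\]

\smallskip
For $j=0$ we take $X^\lambda$. Assume the claim for $j$. For an integer $n\ge1$ and $\iota\in\{-1,0,1\}$, let $f_{n,\iota}$ be obtained from the formula for $f$ by replacing each input $cX^aY^b$ by
\[
cY^{n(a\iota+b)}\times\Psi_{j,\,na,\,nM_1} .
\]
Let $t\in S_{j+1}$ and $x:=G^j(t)\in J$. At $(\eps^t,\eps)$, this replacement has the value
\[
c\,\eps^{n(a(x+\iota)+b)}\big(1+O(\eps^{nM_1})\big).
\]
The formula for $f$ expands into a finite sum of products of at most $2^d$ inputs. Therefore
\[
f_{n,\iota}(\eps^t,\eps)=f\big(\eps^{n(x+\iota)},\eps^n\big)+O\big(\eps^{n(M_1-M_0)}\big).
\]
Since $h(x+\iota)\le M_0$ and $M_1\ge2M_0+1$, it follows from \eqref{leading} that
\begin{equation}\label{power}
f_{n,\iota}(\eps^t,\eps)=c(x+\iota)\,\eps^{nh(x+\iota)}\big(1+O(\eps^{n\gamma})\big).
\end{equation}
The leading coefficient here does not depend on $n$. Given $\lambda$ and $M$, we put $n:=M_2M$ and
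\[
\Psi_{j+1,\lambda,M}:=Y^{-3R\lambda}\cdot\frac{f_{n+16R\lambda,\,0}}{f_{n,0}}\cdot\frac{f_{n-8R\lambda,\,-1}}{f_{n,-1}}\cdot\frac{f_{n-8R\lambda,\,1}}{f_{n,1}} .
\]
All first indices lie between $M/\gamma$ and $2n$. By \eqref{power}, the leading coefficients cancel, and the value at $(\eps^t,\eps)$ is $\eps^{\lambda G(x)}(1+O(\eps^M))$. The depth has increased by at most $1+d+1+2$, and the height is at most $E^j\cdot2nM_1=E^{j+1}M$. This proves the claim.

Finally, fix $j$ and a small $\eps>0$, and consider $\Psi_{j,1,1}(z,\eps)-1$ as a rational formula in $z$. At $z=\eps^t$, its real part is positive if $t$ is the left endpoint of a component of $S_j$, and negative if $t$ is the right endpoint. The proposition now follows from Lemma \ref{real}.
\end{proof}

\section{Consequences for Smale's Problem and sharp o-minimality}\label{consequences}

\begin{proof}[Proof of Theorem B]
Let $A\ge3$. Let $f$ be the sum of products given by the Fact in the introduction, and put $s:=2krt\ge2$. Using balanced trees, we compute $f$ without divisions in depth $d\le\log_2(krt)+3$. Hence
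\[
2^{d+4}\le64s\le s^7 .
\]
At most two edges of the Newton polygon are vertical. Replacing $Y$ by $1/Y$ if necessary, we may therefore assume that $h_f$ has at least $s^A/2-1\ge s^{A-2}$ breakpoints.

We apply Theorem A to the formulas of Proposition \ref{iterate}. We have
\[
32^{4j(d+4)+6}\le2^{30}s^{140j},
\]
and, for our fixed $f$, the logarithmic factor in Theorem A is bounded by a polynomial in $j$. So for all large $j$,
\[
\HL(s^{141j})\ge s^{(A-2)j}-2 .
\]
Since $\HL$ is nondecreasing, it follows that
\[
\liminf_{n\to\infty}\frac{\log\HL(n)}{\log n}\ge\frac{A-2}{141}.
\]
The same holds for $\HA$, and $A$ was arbitrary.
\end{proof}

In a sharply o-minimal structure \cite{bnz}, the definable sets are filtered by two integers, the \textbf{format} and the \textbf{degree}. We need only two consequences of the axioms. First, intersecting with a fixed algebraic set and projecting increase the format and the degree by bounded amounts. Second, the number of connected components of a subset of $\RR$ of given format is bounded by a polynomial in its degree.

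\begin{proof}[Proof of Theorem C]
Assume that such a structure exists. The set of fixed points of $r_F$ is a projection of the intersection of its graph with the diagonal. So the number of its connected components is bounded by a polynomial in $\deg F$. Every limit cycle of $\xi_F$ surrounds the origin and gives an isolated point of this set. The condition $F(0)=0$ can always be achieved by a vertical translation, so $\HL$ is bounded by a polynomial. This contradicts Theorem B.
\end{proof}

\section{Final questions and remarks}\label{final}

\begin{enumerate}
\item How fast does $\HL$ grow? Good upper bounds will be hard to prove: \emph{any bound of the form $\HL(n)\le\exp((\log n)^{C})$ for large $n$ implies that $\mathrm{VP}\ne\mathrm{VNP}$ over $\RR$.} This follows from Theorem A by an argument modelled on \cite{kptt}. The polynomials
\[
\sum_{v\in\{0,1\}^b}\ \prod_{0\le i<b}x_i^{v_i}\prod_{0\le i,l<b}y_{il}^{v_iv_l}
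\]
form a family in VNP. If it is in VP, it has formulas of depth $O(\log^2b)$ by \cite{vsbr}. Substituting $x_i=(-z)^{2^i}$ and $y_{il}=4^{-2^{i+l}}$ gives $\sum_{j<2^b}4^{-j^2}(-z)^j$, which has the sign $(-1)^j$ at $z=4^{2j}$ for $0\le j<2^b$. Theorem A then gives $\HL(n)\ge2^b-3$ for some $n\le\exp(O(\log^2b))$, which is incompatible with the assumed bound.

\item Theorem C does not exclude an o-minimal structure that defines the maps $r_F$ with computable bounds. Is $\HL$ bounded by a computable function?

\item Our construction uses maxima of arbitrarily high order. Is there a polynomial bound for the cycles that appear in the slow--fast limit when the limiting polynomial $F_0$ has only nondegenerate critical points?

\item The polynomials $F_{w,e}$ are close to an even polynomial. Does Theorem B remain true if $F$ is required to be an odd function?
\end{enumerate}

\end{document}
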